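\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{introthm}{Theorem~\ref{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand*{\R}{\mathbf R}
\newcommand*{\Z}{\mathbf Z}
\newcommand*{\C}{\mathcal C}
\newcommand*{\M}{\mathcal M}
\newcommand*{\Mbar}{\overline{\mathcal M}}
\newcommand*{\T}{\mathcal T}
\newcommand*{\Tbar}{\overline{\mathcal T}}
\newcommand*{\Nrv}{\mathcal N}
\newcommand*{\Kos}{\mathbb A}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\pr}{pr}

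\begin{document}
\title{Weights and the growth of cocycles on mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast a cocycle must grow in order to represent a given real cohomology class of a pure mapping class group. The optimal rate is always an integer power of the word length. The exponent is the weight of the class in the mixed Hodge structure of moduli space, minus its degree. We deduce gaps in the possible rates, and the exact growth of the top-weight classes of Chan--Galatius--Payne.
\end{abstract}
\maketitle

\section{Introduction}

A cohomology class of a finitely generated group $G$ is represented by many cocycles, and one would like to find the smallest. For a $G$--invariant cochain $c:G^{k+1}\to\R$, let $|c|(r)$ be the largest value of $|c|$ on a tuple of diameter at most $r$ in a fixed word metric. Bounds on this function have topological content. Bounded cocycles give inequalities of Milnor--Wood type \cite{gromov}, and polynomial bounds are an ingredient in the approach of Connes--Moscovici to the Novikov conjecture \cite{cm}. For hyperbolic groups, every class of degree at least two is bounded \cite{mineyev}.

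For mapping class groups, whose cohomology classes are the characteristic classes of surface bundles, earlier work concerns the two ends of the scale. These groups are automatic \cite{mosher}, so every class has a representative of polynomial growth \cite{meyer}. At the other end, Morita raised the problem of whether their classes are bounded \cite{morita88}, \cite[Problem~6.16]{morita99}; see \cite{hamenstadt} for the Miller--Morita--Mumford classes. This leaves the problem of finding the growth rate of an arbitrary class. As far as we are aware, it was not known that this rate is a power of $r$, or even that there is an optimal rate. We solve the problem completely.

Say that a class has \emph{growth degree $j$} if some representative has $|c|(r)=O(r^j)$, and every representative has $\liminf|c|(r)/r^j>0$. The real cohomology of the pure mapping class group $\PMod(S_{g,n})$ is that of the moduli space $\M_{g,n}$, so it carries Deligne's weight filtration $W$ \cite{deligne}. The \emph{weight} of a nonzero class is the least $w$ for which it lies in $W_w$.

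\begin{introthm}
Suppose that $2g-2+n>0$. A nonzero class in $H^k(\PMod(S_{g,n});\R)$ of weight $k+j$ has growth degree $j$.
\end{introthm}

In particular, a cocycle of growth $o(r^{j+1})$ is cohomologous to one of growth $O(r^j)$. Read in the other direction, the theorem describes the weight filtration using nothing but the word metric. The statement includes $j=0$, but our subject is the unbounded classes, and most of the work in Section~\ref{sec:growth} is needed only for them.

Facts about the Deligne--Mumford compactification now become statements about cocycles. For instance, if $k\ge2$ then a $k$--cocycle of growth $o(r^k)$ is cohomologous to one of growth $O(r^{k-2})$ (Corollary~\ref{gaps}). The top-weight classes in $H^{4g-6}(\M_g)$ found by Chan--Galatius--Payne \cite{cgp} have growth degree $2g$ (Corollary~\ref{top}).

The exponent $j$ counts commuting Dehn twists. The lower bound comes from averaging over twist groups, and is a quantitative form of Gromov's vanishing arguments \cite{gromov}. For the upper bound, we first adapt Mineyev's straightening \cite{mineyev} to the curve graph, with tight geodesics \cite{mm2,bowditchtight,watanabe} in place of local finiteness. A median argument then replaces each simplex of dimension at least two by a chain of bounded norm, all of whose simplices are either of bounded size or supported in the complement of a curve (Theorem~\ref{straighten}). This allows an induction on the surface. We carry it out in a resolution that respects cutting along curves exactly, modelled on the operads of \cite{gk,ksv}. Each twist direction costs a factor of $r$. Long paths in subsurfaces would also cost a factor of $r$, but they can be exchanged for twists because Dehn twists generate.

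That last step fails for general subgroups of finite index, and so does the theorem: a modular curve of positive genus has classes of degree and weight one, and these grow linearly.

\begin{question}
Does every nonzero real cohomology class of a finite-index subgroup of a mapping class group have an integer growth degree?
\end{question}

\begin{question}
For which other smooth aspherical varieties is the weight filtration the filtration by growth?
\end{question}

\section{Background}

Throughout, $S=S_{g,n}$ and $G=\PMod(S)$. The letters $U$ and $V$ denote $S$ or a component of the result of cutting it along a multicurve. Until Section~\ref{sec:twist}, boundary components are treated as punctures. A constant is \emph{uniform} if it depends only on $S$, on the dimension of the chains being considered, and on any constants in the hypotheses. The notations $\lesssim$ and $O(1)$ refer to uniform constants.

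\subsection{Curves and markings}

We refer to \cite{mm2} for the following notions. A \emph{domain} is a connected essential subsurface $Y\subset U$ other than a pair of pants. It has a curve graph $\C Y$ and a subsurface projection $\pi_Y$. We identify a curve $\beta$ with the annulus around it. A curve \emph{cuts} $Y$ if its projection is nonempty, and a set of curves \emph{fills} if it cuts every domain. Write $\diam_YA$ for the diameter of $\pi_Y(A)$, and $d_Y(x,y)=\diam_Y(x\cup y)$. Let $X$ be the graph of complete clean markings of $U$. It is locally finite, with a cofinite action of $\Mod(U)$. Each marking has a \emph{base} in the set $\Pi=\Pi(U)$ of pants decompositions. Let $[t]_\kappa$ be $t$ if $t\ge\kappa$, and zero otherwise. All constants in the following list are uniform.

\begin{enumerate}[label=(M\arabic*)]
\item The graphs $\C Y$ are hyperbolic. Multicurves and markings have bounded projections, and $\pi_Y$ is coarsely Lipschitz on $X$ \cite{mm1,mm2}.
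\item\label{bgi} If every vertex of a geodesic in $\C Z$ cuts $Y\subsetneq Z$, then the geodesic has bounded projection to $\C Y$ \cite{mm2}.
\item\label{df} For each large $\kappa$, the quantities $1+d_X(x,y)$ and $1+\sum_Y[d_Y(x,y)]_\kappa$ are comparable, with constants depending on $\kappa$ \cite{mm2}.
\item\label{gate} For a marking $x$ and a multicurve $\sigma$, there is a marking $x^\sigma$ whose base contains $\sigma$, with $d_Y(x,x^\sigma)$ bounded for all $Y$ not cut by $\sigma$ \cite{bm08}.
\item\label{centroid} Any three markings have a \emph{centroid} $m(x,y,z)$, which projects close to the centre of the corresponding triangle in every $\C Y$ \cite{bm11}. It satisfies the identities of a median algebra up to bounded error \cite{bowditchcm}.
\item\label{pass} If $d_Y(x,y)$ is large and $\partial Y$ cuts $Z$, then $\pi_Z(\partial Y)$ is close to a geodesic from $\pi_Z(x)$ to $\pi_Z(y)$. This is \ref{bgi} when $Y\subset Z$, and follows from Behrstock's inequality \cite{behrstock} otherwise.
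\item\label{tight} Any two curves $\alpha,\beta$ are joined by a tight geodesic. If a vertex $v$ of it cuts $Y\ne U$, then $\pi_Y(v)$ is close to $\pi_Y(\alpha)\cup\pi_Y(\beta)$ \cite{mm2}, \cite[\S4]{watanabe}.
\item\label{ulf} For each $l$ there is an $N$ such that any set of more than $N$ curves contains three whose projections to some $\C Y$ are nonempty and pairwise more than $l$ apart \cite[Thm~A]{watanabe}.
\end{enumerate}

\begin{definition}[Size, hull]
Fix a sufficiently large threshold $\kappa$. The \emph{size} of a finite set of curves $A$ is $|A|=1+\sum_Y[\diam_YA]_\kappa$. If $A$ fills, then a marking or a set of curves lies in the \emph{$N$--hull} of $A$ if its projection to each $\C Y$ lies within $N$ of the union of the geodesics between points of $\pi_Y(A)$.
\end{definition}

Size is monotone in $A$, and it does not increase if it is computed in a subsurface containing $A$. By twisting transversals, we see that a pants decomposition in the $N$--hull of $A$ is the base of a marking in a uniformly larger hull.

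\subsection{Chains}

Chains have real coefficients unless we say otherwise, and $\|\cdot\|$ is the $\ell^1$--norm. Cycles of degree zero have augmentation zero, and \emph{acyclic} refers to reduced homology. We construct equivariant maps by defining them on orbit representatives and averaging, with orientation signs, over stabilisers. These will always act through finite groups.

A \emph{simplex} is a finite nonempty subset $s\subset\Pi$. Oriented simplices $x_0\wedge\dots\wedge x_k$ span an acyclic complex $C(\Pi)$, and we extend $\wedge$ multilinearly. Write $A(s)$ for the set of curves that occur in some vertex of $s$, and $\sigma(s)$ for the set of those that occur in every vertex.

\begin{definition}[Reducible, small]
A simplex $s$ is \emph{reducible} if $\sigma(s)\ne\varnothing$, and \emph{filling} otherwise. It is \emph{$N$--small} if it is reducible, or is the set of bases of a subset of $X$ of diameter at most $N$.
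\end{definition}

If $s$ is filling then $A(s)$ fills, so $s$ has finite stabiliser. There are only finitely many orbits of filling $N$--small simplices.

\subsection{Moduli space and weights}\label{sec:moduli}

Let $\iota:\M\to\Mbar$ be the inclusion of $\M_{g,n}$ in its Deligne--Mumford compactification. Since the boundary is a normal crossing divisor in the orbifold sense, the weight filtration is the shifted Leray filtration of $\iota$ \cite[\S3.2]{deligne}, \cite[\S1]{steenbrink}:
\begin{equation}\label{leray}
W_{k+j}H^k(\M)=\operatorname{im}\big(\mathbb H^k(\Mbar;\tau_{\le j}R\iota_*\R)\to H^k(\M)\big).
\end{equation}
Moreover, $W_{k+j}H^k/W_{k+j-1}H^k$ is a subquotient of a sum of groups $H^{k-j}(\prod_i\Mbar_{g_i,n_i})$, with one product for each boundary stratum of codimension $j$.

The Weil--Petersson completion $\Tbar$ of Teichm\"uller space $\T$ is CAT(0), the subset $\T$ is convex and dense, and $\Tbar/G=\Mbar$; see \cite{wolpert,hk}. Let $\sigma(x)$ be the multicurve that is pinched at $x\in\Tbar$. The sets $\Tbar_\sigma=\{x:\sigma(x)\supset\sigma\}$ are closed and convex. The stabiliser of $x$ contains the group of multitwists about $\sigma(x)$ with finite index. Every sufficiently small open ball $B$ about $x$ is \emph{good}, by which we mean that $\sigma(y)\subset\sigma(x)$ for all $y\in B$, and that $gB$ meets $B$ only if $gx=x$.

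\section{Straightening}

In this section $U$ is not a pair of pants. For a finite filling set $A$ and a simplex $u$, put
\[
w_A(u)=|A(u)|+\max_{\beta\in A(u)}\diam_\beta A.
\]
We write $b_u$ for the coefficient of $u$ in a chain $b$.

\begin{theorem}\label{straighten}
There is a $\Mod(U)$--equivariant chain map $\rho:C(\Pi)\to C(\Pi)$ that is the identity on reducible simplices, and for each $k$ a number $N$, such that the following hold for every $k$--simplex $s$ and finite filling set $A\supset A(s)$.
\begin{enumerate}[label=(\roman*)]
\item Every simplex $u$ of $\rho(s)$ is $N$--small, lies in the $N$--hull of $A$, and has $|A(u)|\le N|A|$.
\item If $k\ge2$, then $\|\rho(s)\|\le N$.
\item $\sum_u|\rho(s)_u|\,w_A(u)\le N|A|$.
\end{enumerate}
\end{theorem}

\subsection{A bicombing}

Give $\Pi$ the Hausdorff metric $d$ coming from $\C U$. It is roughly isometric to $\C U$, so we speak of geodesics $[x,y]$ and of centres of triangles in $\Pi$. Gromov products are written $(x|y)_p$. Let $T_L(x,y)$ be the set of $p\in\Pi$ such that $(x|y)_p\le L$, and $\pi_Y(p)$ lies within $L$ of $\pi_Y(x)\cup\pi_Y(y)$ for all $Y\neq U$. By \ref{ulf}, a unit ball contains boundedly many points of $T_L(x,y)$. As this set lies near $[x,y]$, it follows that
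\begin{equation}\label{count}
\#\{p\in T_L(x,y):i\le d(o,p)\le i+1\}\lesssim1\quad\text{for all }o\in\Pi\text{ and }i\ge0.
\end{equation}

\begin{lemma}\label{chi}
There are uniform $L,\varepsilon>0$ and an equivariant family of functions $\chi_{xy}=\chi_{yx}:\Pi\to[0,1]$, supported in $T_L(x,y)$, such that $\chi_{xy}$ takes the value $1$ uniformly close to every point of $[x,y]$, and
\[
|\chi_{xy}(p)-\chi_{xz}(p)|\lesssim e^{-\varepsilon(y|z)_p}.
\]
\end{lemma}

\begin{proof}
Take a tight geodesic from a curve $\alpha\in x$ to a curve of $y$, and a vertex $v$ on it at distance at least $3$ from $\alpha$. Then $\alpha$ cuts every domain that $v$ does not. If $\hat x$ is a marking with base $x$, then \ref{gate} and \ref{tight} show that the base of $\hat x^v$ lies in $T_{L_0}(x,y)$ for a uniform $L_0$. So does $x$. Thus $T_{L_0}(x,y)$ is coarsely dense along $[x,y]$.

For small $\varepsilon$, the usual construction of visual metrics \cite[\S5]{vaisala} gives an equivariant family of metrics $\delta_p$ on $\Pi$ with $\frac12e^{-\varepsilon(x|y)_p}\le\delta_p(x,y)\le e^{-\varepsilon(x|y)_p}$ for $x\ne y$. Choose $R$ large compared with $L_0$, put $\Lambda=2e^{\varepsilon R}$, and let $\chi_{xy}(p)$ be the positive part of
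\[
\sup\{1-\Lambda\delta_p(x,x')-\Lambda\delta_p(y,y'):p\in T_{L_0}(x',y')\}.
\]
Only the assertion about the support needs proof. If $\chi_{xy}(p)>0$, then $p\in T_{L_0}(x',y')$, where either $x'=x$ or $(x|x')_p\ge R$, and likewise for $y'$. By hyperbolicity, $(x|y)_p$ is bounded independently of $R$. Let $Y\ne U$ be cut by $p$. If $\partial Y$ is within $R/2$ of $p$, then \ref{bgi} shows that replacing $x',y'$ by $x,y$ changes their projections to $\C Y$ by a bounded amount. Otherwise $\partial Y$ is far from one of $[p,x]$ and $[p,y]$, and we apply \ref{bgi} to that geodesic.
\end{proof}

Put $D(x,y)=\sum_p\chi_{xy}(p)$. This plays the role of the modified metric of Mineyev--Yu \cite{my}. By Lemma~\ref{chi} and \eqref{count}, $D(x,y)$ is comparable to $1+d(x,y)$, and
\begin{equation}\label{Dlip}
|D(x,y)-D(x,z)|\lesssim1+d(y,z).
\end{equation}
If $m$ is a centre of $x,y,z$ and $p$ is uniformly close to $[x,m]$, then
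\begin{equation}\label{fourpoint}
|D(x,y)-D(p,y)-D(x,z)+D(p,z)|\lesssim e^{-\varepsilon d(p,m)/2}.
\end{equation}
Indeed, a point $p'$ contributes $\lesssim\exp(-\varepsilon\max\{(x|p)_{p'},(y|z)_{p'}\})$ to the left side. By tree approximation, the maximum is at least $d(o,p')+d(p,m)/2-O(1)$, where $o$ is the midpoint of $[p,m]$. Now sum using \eqref{count}. The case $y=p$ shows that
\begin{equation}\label{Dadd}
D(x,z)=D(x,p)+D(p,z)+O(1)\quad\text{for $p$ uniformly close to }[x,z].
\end{equation}

Let $h_{xy}(p)=\frac12(D(x,p)-D(y,p)+D(x,y))$. On $T_L(x,y)$ this is $D(x,p)+O(1)$, and it is a uniform quasiisometry to $[0,D(x,y)]$, by \eqref{Dadd}. Hence there is a uniform $H$ such that, for $0\le\tau\le D(x,y)$, the function
\[
p\mapsto\chi_{xy}(p)\max\{0,\,2-|h_{xy}(p)-\tau|/H\}
\]
has sum at least $1$. Normalise it to a probability measure $\mu^{xy}_\tau$. Let $\mu^{xy}_\tau$ be $x$ for $\tau<0$, and $y$ for $\tau>D(x,y)$. Then $\mu^{xy}_\tau=\mu^{yx}_{D(x,y)-\tau}$, and the union of the supports of $\mu^{xy}_\tau$ and $\mu^{xy}_{\tau+1}$ has uniformly bounded diameter and cardinality.

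\begin{lemma}\label{converge}
If $m$ is a centre of $x,y,z$, then $\int_{-\infty}^{D(x,m)}\|\mu^{xy}_\tau-\mu^{xz}_\tau\|\,d\tau\lesssim1$.
\end{lemma}

\begin{proof}
Let $0\le\tau\le D(x,m)$, and let $p$ lie in either support. By \eqref{Dadd}, $p$ is uniformly close to $[x,m]$, and $D(x,m)-\tau\lesssim1+d(p,m)$. By Lemma~\ref{chi} and \eqref{fourpoint}, both $\chi_{xy}(p)-\chi_{xz}(p)$ and $h_{xy}(p)-h_{xz}(p)$ are exponentially small in $D(x,m)-\tau$. Hence so is the integrand.
\end{proof}

Define $\Gamma(x,y)=\int_\R\mu^{xy}_\tau\wedge\mu^{xy}_{\tau+1}\,d\tau$. This is equivariant and antisymmetric, and $\partial\Gamma(x,y)=y-x$. Its edges have uniformly bounded length, and those meeting any given unit ball have uniformly bounded total norm.

\begin{proposition}\label{rips}
We have $\|\Gamma(x,y)+\Gamma(y,z)+\Gamma(z,x)\|\lesssim1$ for all $x,y,z\in\Pi$. Furthermore, for all $k\ge1$ and $N$ there is an $N'$ with the following property. Any $k$--cycle $b$ whose simplices have diameter at most $N$ and lie in the $N$--hull of a filling set $A$ bounds a chain of norm at most $N'\|b\|$, whose simplices have diameter at most $N'$ and lie in the $N'$--hull of $A$.
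\end{proposition}

\begin{proof}
Let $m$ be a centre of $x,y,z$, and let $\Gamma^-(x,y)$ be the part of the integral with $\tau\le D(x,m)$. By symmetry and \eqref{Dadd}, $\Gamma(x,y)=\Gamma^-(x,y)-\Gamma^-(y,x)+O(1)$. By Lemma~\ref{converge}, $\Gamma^-(x,y)-\Gamma^-(x,z)=O(1)$. The first statement follows.

For the second, fix a vertex $o$ of $b$ and a total order on $\Pi$. For $s=x_0\wedge\dots\wedge x_l$ in increasing order, write $\mu^i_\tau=\mu^{ox_i}_\tau$, and put
\[
Js=\int_\R\sum_i(-1)^i\mu^0_\tau\wedge\dots\wedge\mu^i_\tau\wedge\mu^i_{\tau+1}\wedge\dots\wedge\mu^l_{\tau+1}\,d\tau.
\]
The integrand is the prism homotopy between the chain maps induced by $x\mapsto\mu^{ox}_\tau$ and $x\mapsto\mu^{ox}_{\tau+1}$, so $\partial Jb=b$. It vanishes for $\tau>\max_iD(o,x_i)$. If $l\ge1$, then each term has two factors with the same time parameter, so its norm is at most the norm of their difference. When $\diam s\le N$, Lemma~\ref{converge} and \eqref{Dlip} therefore give $\|Js\|\lesssim1$. The simplices of $Js$ have bounded diameter, since their vertices $p$ lie near $[o,x_0]$ and have $D(o,p)=\tau+O(1)$. They lie in a uniform hull of $A$ because the sets $T_L(o,x_i)$ do.
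\end{proof}

\subsection{Filling with small simplices}

A simplex of bounded diameter in the curve graph need not be small. The next lemma deals with this by approximating finite sets of markings with cube complexes, in the spirit of \cite{bowditchcm,bhs}.

\begin{lemma}\label{finitefill}
For all $k\ge0$ and $N$ there is an $N'$ with the following property. Let $A$ be a filling set, and let $z$ be an integral $k$--cycle of $N$--small simplices with $\|z\|\le N$, whose vertex set has diameter at most $N$ and lies in the $N$--hull of $A$. Then $z$ bounds an integral chain that satisfies the same conditions with $N'$ in place of $N$.
\end{lemma}

\begin{proof}
Suppose not. Take a counterexample $(z_i,A_i)$ for each $N'=i$, and pass to an ultrapower. In this proof, curves, domains and markings are sequences of such objects modulo a nonprincipal ultrafilter, and a quantity is \emph{finite} if it is bounded along the ultrafilter. The $z_i$ define an ordinary integral cycle $z$, with finitely many simplices.

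Let $\mathbf X$ be the set of markings that lie in a finite hull of $(A_i)$ and at finite distance from $z$ in the curve graph. It is a union of \emph{galaxies}, that is, of classes of markings at finite distance from one another. By \ref{centroid}, the set $M$ of these galaxies is a median algebra. Let $E$ be the simplicial complex on $\mathbf X$ whose simplices are the finite sets that lie in one galaxy, or whose bases share a curve. Let $E_\Pi$ be its image under the base map, and let $E_M$ be its image under $\mathbf X\to M$.

The cycle $z$ lies in $E_\Pi$. Indeed, its vertices lift to $\mathbf X$, and hence so do its reducible simplices. A filling small simplex lifts to one galaxy, and this is contained in $\mathbf X$ because every domain is cut by one of the bases. A filling of $z$ in $E_\Pi$ would contradict the choice of the $z_i$. It therefore suffices to show that $E\to E_\Pi$ and $E\to E_M$ are isomorphisms on integral homology, and that $E_M$ is acyclic.

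Let $s\subset M$ be finite. Call a domain \emph{large} for $s$ if representatives of $s$ have projection of infinite diameter there. By \ref{df}, there is a large domain whenever $s$ has more than one element. Call a curve \emph{admissible} for $s$ if every galaxy of $s$ contains a marking with that curve in its base. An admissible curve cuts no large domain.

\medskip\noindent\underline{Claim:} Suppose that $s$ has more than one element, and that some curve cuts no large domain. Then there is an admissible curve $\alpha$ such that every curve crossing $\alpha$ cuts a large domain.

The large domains fill a proper subsurface. (Finitely many of them fill it, as chains of subsurfaces have bounded length.) Let $\alpha$ be one of its boundary curves. Then $\alpha$ cuts no large domain, but every curve crossing $\alpha$ does cut one. Let $Z$ be cut by $\alpha$. It is not large, and it meets some large $Y$ essentially. It is not contained in $Y$, so $\partial Y$ cuts $Z$. By \ref{pass}, $\pi_Z(\partial Y)$ is at finite distance from $\pi_Z(x)$ for any $x$ in a galaxy of $s$. The same holds for $\pi_Z(\alpha)$, because $\alpha$ does not cross $\partial Y$. By \ref{gate}, $d_Z(x,x^\alpha)$ is thus finite for every domain $Z$, so $x^\alpha$ is in the galaxy of $x$. This proves the claim.

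\medskip
A simplicial surjection is a homology isomorphism if the preimage of every barycentre is contractible, as one sees by filtering by preimages of skeleta. For $E\to E_\Pi$, these preimages are products of (possibly infinite) simplices. This is clear over a reducible simplex. Over a filling simplex it holds because, by \ref{df}, all lifts lie in the same galaxy.

For $E\to E_M$, the preimage of a vertex is a simplex. The preimage of any other barycentre is a union of products of simplices, one for each admissible curve. If $\sigma$ is a multicurve of admissible curves, then $x^\sigma$ is in the galaxy of $x$ for every relevant $x$. Hence several of these products intersect exactly when the corresponding curves are disjoint, and the intersection is again a product of simplices. By the claim, the nerve is a cone.

It remains to show that each finite subset $F\subset M$ lies in a contractible full subcomplex of $E_M$. We may enlarge $F$ so that it spans a connected subgraph. Indeed, given $x,y\in\mathbf X$, a finite path in the curve graph gives markings $x=x_0,\dots,x_l=y$ such that each consecutive pair of galaxies has an admissible curve. The markings $m(x,y,x_i)$ lie in $\mathbf X$, and passing to them creates no new large domains for a consecutive pair. By the claim, they give a path in $E_M$.

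The subalgebra generated by $F$ is finite, so it is the vertex set of a CAT(0) cube complex $\Delta$ \cite{roller}. By \ref{gate} and \ref{centroid}, the vertices for which a curve $\alpha$ is admissible span a convex subcomplex $\Delta_\alpha$. We show that these cover $\Delta$. They clearly contain all vertices.

The hyperplane dual to an edge $ab$ separates two elements of $F$, and hence two elements $a',b'$ that are adjacent in $E_M$. We may assume that $a=m(a,b,a')$ and $b=m(a,b,b')$. Every domain that is large for $\{a,b\}$ is then large for $\{a',b'\}$, so the claim applies to $\{a,b\}$.

Next consider a square $abcd$, and let $Y$ and $Z$ be large for $\{a,b\}$ and $\{a,d\}$ respectively. By \ref{centroid} and hyperbolicity, $d_Y(a,d)$, $d_Y(b,c)$, $d_Z(a,b)$ and $d_Z(d,c)$ are finite. In particular $Y\neq Z$, and opposite sides have the same large domains. If $\partial Y$ cut $Z$, then \ref{pass} would put $\pi_Z(\partial Y)$ at finite distance from both $\pi_Z(a)$ and $\pi_Z(d)$, which is impossible. By symmetry, $Y$ and $Z$ are disjoint. Given a cube of dimension at least two, the curve that the claim provides for one of its edges therefore cuts no domain that is large for any of its edges. So the claim applies to the whole cube.

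Finally, the full subcomplex of $E_M$ on the vertices of $\Delta$ is the union of the simplices on the vertex sets of the $\Delta_\alpha$. By the nerve theorem it is homotopy equivalent to $\Delta$, which is contractible.
\end{proof}

\subsection{The proof of Theorem~\ref{straighten}}

\begin{lemma}\label{linear}
For all $k\ge1$ and $N$ there is an $N'$ such that any $k$--cycle $b$ of $N$--small simplices in the $N$--hull of a filling set $A$ bounds a chain of $N'$--small simplices in the $N'$--hull of $A$, of norm at most $N'\|b\|$.
\end{lemma}

\begin{proof}
Small simplices have bounded diameter, so Proposition~\ref{rips} gives a filling $c$ by simplices of diameter at most $R$ in the $R$--hull, with $R$ uniform. Define an integral chain map $\psi$ on all such simplices of dimension at most $k+1$, by induction on dimension. Let $\psi$ be the identity on $N$--small simplices, and otherwise use Lemma~\ref{finitefill} to fill $\psi(\partial s)$. The chain $\psi(c)$ is as required.
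\end{proof}

\begin{proof}[Proof of Theorem~\ref{straighten}]
Let $R$ bound the lengths of the edges of all $\Gamma(x,y)$. By Lemma~\ref{finitefill}, the ends of a filling edge $u$ of length at most $R$ are joined by a path of boundedly many uniformly small edges, in a uniform hull of $A(u)$. Averaging gives an equivariant choice $\psi(u)$. Put $\psi(u)=u$ for reducible $u$. For a filling edge, define $\rho(x\wedge y)=\psi\Gamma(x,y)$.

On reducible edges, $\psi\Gamma$ differs from the identity by a chain of bounded norm. By Proposition~\ref{rips}, $\|\rho(\partial s)\|\lesssim1$ for every $2$--simplex $s$. Now define $\rho(s)$ for filling simplices of dimension $k\ge2$ inductively, by applying Lemma~\ref{linear} to $\rho(\partial s)$ with $A=A(s)$ and averaging. This gives (ii) and the first two parts of (i).

Let $u$ be a simplex of $\rho(s)$, and lift its vertices to markings $x_i$ in a uniform hull of $A$. Then $d_Y(x_i,x_{i'})\le\diam_YA+O(1)$ for all $Y$. Using \ref{df} to pass to a larger uniform threshold $\kappa'$, we obtain
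\[
|A(u)|\lesssim1+\sum_{i,i'}\sum_Y[d_Y(x_i,x_{i'})]_{\kappa'}\lesssim|A|.
\]
This completes (i), and gives (iii) unless $s$ is a filling edge $x\wedge y$. In that case, each $u$ lies near a vertex $v$ of $[x,y]$. By \ref{bgi}, if $\kappa'$ is large then only proper domains with boundary uniformly close to $v$ contribute to the sum above. Thus $w_A(u)\lesssim1+\sum[\diam_YA]_\kappa$, summed over those domains. The simplices near each $v$ have bounded total norm, each domain is counted for boundedly many $v$, and $d(x,y)\lesssim|A|$. Summing over $v$ gives (iii).
\end{proof}

\section{Growth}\label{sec:growth}

\begin{theorem}\label{main}
Suppose that $2g-2+n>0$. A nonzero class in $H^k(\PMod(S_{g,n});\R)$ of weight $k+j$ has growth degree $j$.
\end{theorem}

We build a resolution of $\R$ over $G$ whose generators have a definite number of twist directions, and show that this number detects the weight. We then compare this resolution with the bar resolution in both directions.

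\subsection{A complex of products}

Let $K^\circ(V)$ be the graded vector space spanned by the oriented filling simplices of $V$. If $V$ is a pair of pants, this is a copy of $\R$ in degree zero. Put
\[
K(U)=\bigoplus_\sigma\bigotimes_VK^\circ(V),
\]
where $\sigma$ runs over multicurves, including the empty one, and $V$ runs over the components of $U\smallsetminus\sigma$. Tensor products follow the Koszul sign rule. A \emph{cell} $e$ thus consists of a multicurve $\sigma(e)$ and a filling simplex $s_V$ in each piece. Call $e$ \emph{reducible} if $\sigma(e)\ne\varnothing$, and let $A(e)=\sigma(e)\cup\bigcup A(s_V)$. The stabiliser of $e$ contains the multitwists about $\sigma(e)$ with finite index. Note that $K_0(U)=\R[\Pi]$.

Let $K(U,\sigma)$ be spanned by the cells with $\sigma(e)\supset\sigma$. We append $[A]$ to restrict to cells with $A(e)\subset A$.

\begin{lemma}\label{K}
There are differentials on the $K(U)$ and chain maps $\lambda:C(\Pi(U))\to K(U)$, natural under homeomorphisms, with the following properties.
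\begin{enumerate}[label=(\alph*)]
\item $K(U,\sigma)$ is the tensor product of the complexes $K(V)$ over the pieces $V$ of $U\smallsetminus\sigma$.
\item Each $K(U,\sigma)[A]$ is a subcomplex, and is either zero or acyclic.
\item $\lambda$ is the identity on vertices and on filling simplices, and $\lambda(s)\in K(U,\sigma(s))[A(s)]$.
\item In each dimension, the coefficients of $\partial e$ and $\lambda(s)$ belong to a finite set. In particular, $\|\partial e\|\lesssim1$ and $\|\lambda(s)\|\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We induct on the complexity of $U$. The Leibniz rule defines $\partial$ on reducible cells. Property (a) for the pieces gives (a) for $U$, and then (b) holds for $\sigma\ne\varnothing$. For reducible $s$, by induction on dimension, let $\lambda(s)$ be the filling of $\lambda(\partial s)$ of least $\ell^2$--norm in $K(U,\sigma(s))[A(s)]$. For filling $s$, define its boundary in $K(U)$ to be $\lambda(\partial s)$. These choices are natural. They are determined by finitely many possible systems of linear equations, since the number of cells with curves in $A(s)$ is uniformly bounded. This gives (c) and (d).

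Let $\Pi[A]$ be the set of pants decompositions contained in $A$. For $\sigma\ne\varnothing$, the simplices of $\Pi[A]$ with $\sigma(s)\supset\sigma$ span a complex that $\lambda$ maps to $K(U,\sigma)[A]$, and these two complexes are both zero or both acyclic. By Mayer--Vietoris, $\lambda$ is a quasi-isomorphism between the reducible parts of $C(\Pi[A])$ and $K(U)[A]$. It is an isomorphism on the quotients, so (b) also holds for $\sigma=\varnothing$.
\end{proof}

\begin{lemma}\label{H1}
The complex of coinvariants $K(U)_{\PMod(U)}$ has $H_1=0$.
\end{lemma}

\begin{proof}
Write $G'=\PMod(U)$. Since $K(U)$ is acyclic, there is an exact sequence
\[
H_1(G';\R[\Pi])\to H_1(G';\R)\to H_1(K(U)_{G'})\to0.
\]
The first map is onto, because $G'$ is generated by Dehn twists and each of these fixes a pants decomposition.
\end{proof}

\subsection{Twisting}\label{sec:twist}

We now resolve the stabilisers of cells, as in \cite{wall}, while keeping track of the amount of twisting. From here on, homeomorphisms distinguish boundary components from punctures.

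Fix an integer $\nu$ divisible by the order of every finite subgroup of every $\Mod(U)$, and mark $\nu$ points on each boundary component. Let $\Mod^\partial(U)$ be the mapping class group for which homeomorphisms and isotopies preserve the set of marked points. It is an extension of $\Mod(U)$ by $\Z^{\partial U}$, generated by fractional twists $t_\beta$ with $t_\beta^\nu$ a Dehn twist. The class of this extension is $\nu$ times the class obtained with one marked point on each component, so the extension splits over finite subgroups.

\begin{definition}[Framing]
For each orbit of filling simplices $s$ of $U$, choose a finite subgroup $\Phi_s<\Mod^\partial(U)$ that maps isomorphically to the stabiliser of $s$. The elements of $\Mod^\partial(U)/\Phi_s$ are \emph{framed simplices}. The framings $\tilde s$ of a filling simplex form a $\Z^{\partial U}$--torsor.

To cut along a curve $\alpha$, we mark $\nu$ points on it. Sliding these changes the identification of the pieces by a power of $t_{\alpha'}t_{\alpha''}^{-1}$, where $\alpha'$ and $\alpha''$ are the two sides of $\alpha$. A \emph{framing} $\tilde e$ of a cell $e$ is a framing of each $s_V$, modulo these elements. The framings of $e$ form a torsor over $\Z^{\sigma(e)\cup\partial U}$, on which the Dehn twist about $\alpha\in\sigma(e)$ acts as $t_\alpha^\nu$.
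\end{definition}

For a finite set $B$ of curves and boundary components, let $\Kos_B$ be the cellular chain complex of the standard grid in $\R^B$. It is the graded commutative algebra on generators $t_\beta^{\pm1}$ of degree zero and $\eta_\beta$ of degree one, with $\partial\eta_\beta=t_\beta-1$. Write $\eta_I=\prod_{\beta\in I}\eta_\beta$. Let $P(U)$ have basis the elements $\eta_I\tilde e$, where $\tilde e$ is a framed cell and $I\subset\sigma(e)\cup\partial U$. Such an element \emph{lies over} $e$. It has degree $\dim e+\#I$ and \emph{twist degree} $\#I$. The part of $P(U)$ over $e$ is a free $\Kos_{\sigma(e)\cup\partial U}$--module of rank one. Setting $t_\beta=1$ and $\eta_\beta=0$ defines a map $\pr:P(U)\to K(U)$.

For $\beta\in\partial V$, define $\C\beta$ like an annular curve graph, using arcs that run from a marked point of $\beta$ to the other end of the compactified cover of $V$ corresponding to $\beta$. Up to uniform errors, distances in these graphs are absolute values of relative twisting numbers. Up to uniform errors, these numbers are additive, are unchanged when $V$ is enlarged, and add when arcs on the two sides of a curve are concatenated. In particular, finite groups have uniformly bounded orbits. We can therefore equivariantly assign a uniformly bounded set $\pi_\beta(\tilde s)\subset\C\beta$ to each framed simplex $\tilde s$ of $V$ and each $\beta\in\partial V$. For a framed cell of $U$, this defines $\pi_\beta(\tilde e)$ for $\beta\in\partial U$, and concatenation defines it for $\beta\in\sigma(e)$. Up to a uniform error, $t_\beta^m$ shifts $\pi_\beta(\tilde e)$ by $m/\nu$ and does not move the other projections.

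\begin{definition}[Near, mass]
A \emph{reference} is a finite filling set $A$ together with a uniformly bounded set $\pi_\beta(A)\subset\C\beta$ for each $\beta\in\partial U$. For example, a framed simplex determines a reference $A(\tilde s)$. Put $w_\beta=1+\diam_\beta A$. The element $\eta_I\tilde e$ is \emph{$N$--near} $A$ if $A(e)$ lies in the $N$--hull of $A$, and $\pi_\beta(\tilde e)$ is within $Nw_\beta$ of $\pi_\beta(A)$ for all $\beta\in\sigma(e)\cup\partial U$. Its \emph{$A$--mass} is $\prod_{\beta\in I}w_\beta^{-1}$. A chain $z$ is $N$--near $A$ if its basis elements are. We write $m_A(z;e)$ for the $\ell^1$--norm, weighted by mass, of the part of $z$ over $e$.
\end{definition}

\begin{proposition}\label{P}
There are natural differentials making each $P(U)$ a differential graded $\Kos_{\partial U}$--module, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\pr$ is a chain map.
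\item The part $P(U,\sigma)$ over $K(U,\sigma)$ is the tensor product of the $P(V)$ over the pieces of $U\smallsetminus\sigma$, with the two actions of $\Kos_\alpha$ identified for each $\alpha\in\sigma$.
\item For a framed simplex $\tilde s$, the chain $\partial\tilde s$ lies over $K(U)[A(s)]$, is uniformly near $A(\tilde s)$, and has uniformly bounded $A(\tilde s)$--mass.
\end{enumerate}
\end{proposition}

We prove this together with the next lemma, whose proof uses the proposition only over cells of dimension at most $k+1$.

\begin{lemma}[Lifting]\label{lift}
Let $z\in P_k(U)$ be a cycle that is $N$--near a reference $A$. Let $b\in K_{k+1}(U)$ have its curves in the $N$--hull of $A$, with $\partial b=\pr z$. There is a chain $\tilde b$, uniformly near $A$, such that $\partial\tilde b=z$, $\pr\tilde b=b$, and
\[
m_A(\tilde b;e)\lesssim\sum_{e':A(e')\supset A(e)}\big(|b_{e'}|+m_A(z;e')\big)\quad\text{for every cell }e.
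\]
The part of $\tilde b$ of twist degree zero has norm $\|b\|$.
\end{lemma}

\begin{proof}
Suppose that $\eta_I\tilde e$ is uniformly near $A$. Its boundary is $(\partial\eta_I)\tilde e$, plus terms in which one factor $\tilde s_V$ is replaced by $\partial\tilde s_V$. As $A(e)$ lies in a uniform hull of $A$, the numbers $w_\beta$ for $A(\tilde s_V)$ are at most a uniform multiple of those for $A$, and for $\beta\in\partial V$ they are bounded. By Proposition~\ref{P}(c), the additional terms are thus uniformly near $A$, and their $A$--mass is at most a uniform multiple of that of $\eta_I\tilde e$. They lie over lower-dimensional cells with curves in $A(e)$, of which there are boundedly many.

Lift each cell of $b$ to a framed cell near $A$, obtaining a chain $b_0$, and put $z_0=z-\partial b_0$. Then $\pr z_0=0$. Suppose that the cycle $z_i$ lies over cells of dimension at most $k-i$. Its part over a cell of dimension $k-i$ is an $i$--cycle in a grid, contained in a box whose side in direction $\beta$ has length $\lesssim w_\beta$. Sweeping across this box one direction at a time gives a filling whose mass is at most a uniform multiple of the mass of the cycle. Let $b_{i+1}$ be the sum of these fillings, and put $z_{i+1}=z_i-\partial b_{i+1}$. Then $z_{k+1}=0$, and $\tilde b=\sum b_i$ satisfies the estimates by the first paragraph.
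\end{proof}

\begin{proof}[Proof of Proposition~\ref{P}]
By induction on complexity, (b) defines the differential over reducible cells. For a framed edge, let $\partial\tilde s$ be a lift of $\partial s$ to two framed vertices near $A(\tilde s)$. In higher dimensions, apply Lemma~\ref{lift} with $z=0$, $b=\partial s$ and $A=A(\tilde s)$, and put $\partial\tilde s=\tilde b$. Average over $\Phi_s$, and extend by equivariance and the Leibniz rule.
\end{proof}

Let $F_pP(U)$ be the subcomplex lying over cells of dimension at most $p$. Grids are acyclic, so $\pr:F_pP(U)\to K_{\le p}(U)$ is a quasi-isomorphism. In particular $P(U)$ is acyclic. Basis elements have finite stabilisers, so $P(S)$ is a projective resolution of $\R$ over $\R[G]$.

Let $Q(U)$ be obtained from $P(U)$ by identifying all framings of each cell, and then taking coinvariants under $\PMod(U)$. It is a quotient complex, and we write $z\mapsto\bar z$ for the quotient map. The $\eta_\beta$ survive, and the differential of $Q(U)$ never lowers twist degree. The quotient of $Q(U)$ by its part of positive twist degree is $K(U)_{\PMod(U)}$.

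The map $P(S)_G\to Q(S)$ is a filtered quasi-isomorphism. Indeed, over each orbit of cells it is, up to the action of a finite group, the map from the chain complex of a subdivided torus onto the exterior algebra on the $\eta_\beta$.

\subsection{The weight filtration}

Let $F_pH_k(G)$ be the image of $H_k(F_pP(S)_G)$ in $H_k(G;\R)$. It consists of the classes represented by cycles all of whose terms have twist degree at least $k-p$. The next proposition is related to the homotopy-theoretic description of $\Mbar$ by Charney--Lee \cite{cl}.

\begin{proposition}\label{weight}
$W_{k+j}H^k(G)$ is the annihilator of $F_{k-j-1}H_k(G)$.
\end{proposition}

\begin{proof}
Any acyclic complex $C$ of $G$--modules filters $H_k(G)=H_k(G;C)$ by the images of the groups $H_k(G;C_{\le p})$. Equivariant augmentation-preserving chain maps respect these filtrations. The filtration $F_p$ is the one given by $C=K(S)$.

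Cover $\Mbar$ by the images of finitely many good balls in $\Tbar$. Such covers refine all open covers. Let $\Nrv$ be the nerve of the family of all translates of these balls. Each nonempty intersection meets $\T$ in a nonempty convex set. Hence the $p$th term of the \v Cech filtration of $H^k(\M)=H^k_G(\T)$ for this cover is the annihilator of the image of $H_k(G;C_{\le p-1}(\Nrv))$. As $\Mbar$ is compact and Hausdorff, the direct limit of the \v Cech spectral sequences is the Leray spectral sequence of $\iota$. By \eqref{leray}, it suffices to show that $C(\Nrv)$ and $K(S)$ give the same filtration, for every such cover.

For a simplex $u$ of $\Nrv$, let $\sigma(u)$ be the multicurve that is pinched at the centres of all its balls. The stabiliser of $u$ contains the multitwists about $\sigma(u)$ with finite index. Let $\Nrv_\sigma$ consist of the simplices with $\sigma(u)\supset\sigma$. The balls centred on $\Tbar_\sigma$ cover it, because the balls are good. If some of them intersect, then they do so in $\Tbar_\sigma$, by closest-point projection. So $\Nrv_\sigma$ is contractible.

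Thus $e\mapsto C(\Nrv_{\sigma(e)})$ and $u\mapsto K(S,\sigma(u))$ are acyclic carriers. Multitwists about $\sigma$ act trivially on $\Nrv_\sigma$ and on $K(S,\sigma)$, so each stabiliser acts on its carrier through a finite group. We obtain equivariant augmentation-preserving chain maps in both directions.
\end{proof}

\subsection{The lower bound}

Let $C(G)$ be the homogeneous bar resolution.

\begin{proposition}\label{lower}
Suppose that a $k$--cocycle $c$ is nonzero on $F_{k-j}H_k(G)$. Then $\liminf|c|(r)/r^j>0$.
\end{proposition}

\begin{proof}
Fix a smooth compactly supported $\varphi\ge0$ on $\R$ whose integer translates sum to $1$, and let $r$ be a positive integer. For each orbit of cells, choose $e$ and a framing $\tilde e_0$. Write $\sigma=\sigma(e)$, and let $T^m\in G$ be the multitwist with exponents $m\in\Z^\sigma$. To the framing $t^v\tilde e_0$, assign the probability measure
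\[
\sum_{m\in\Z^\sigma}\Big(\prod_{\alpha\in\sigma}\frac1r\varphi\Big(\frac{m_\alpha-v_\alpha/\nu}r\Big)\Big)T^m.
\]
This assignment is equivariant under multitwists about $\sigma$. By averaging, we obtain a $G$--equivariant map $\mu_r$ from framed cells to probability measures on $G$. The $l$--fold finite differences of $v\mapsto\mu_r(t^v\tilde e)$ have norm $O(r^{-l})$.

Define an equivariant chain map $\Psi_r:P(S)\to C(G)$ as follows. On framed vertices it is $\mu_r$. On any other basis element $b=\eta_I\tilde e$, it is the cone on $\Psi_r(\partial b)$ with apex $\mu_r(\tilde e)$. For fixed $b$, the support of $\Psi_r(b)$ has diameter $O(r)$. We claim that, for fixed $b$ and fixed $\alpha_1,\dots,\alpha_l\in\sigma(e)$, not necessarily distinct,
\[
\big\|\Psi_r\big((t_{\alpha_1}-1)\cdots(t_{\alpha_l}-1)b\big)\big\|=O(r^{-\#I-l}).
\]
We induct on the degree. The chain $\partial b$ is a sum of terms $\pm(t_\alpha-1)\eta_{I\smallsetminus\alpha}\tilde e$, and of multiples of basis elements of $P(S,\sigma(e))$ of twist degree at least $\#I$. Also $\partial(t^vb)=t^v\partial b$. Hence the $l$--fold differences of $v\mapsto\Psi_r(\partial(t^vb))$ are $O(r^{-\#I-l})$ for every $l$. The claim follows from the Leibniz rule for differences.

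Now let $z\in P_k(S)$ have twist degree at least $j$ and represent a class on which $c$ is nonzero. The number $c(\Psi_rz)$ is nonzero and independent of $r$, whereas $\Psi_rz$ has norm $O(r^{-j})$ and diameter $O(r)$.
\end{proof}

\subsection{The upper bound}

We first lift the map of Theorem~\ref{straighten} to $P(U)$.

\begin{lemma}\label{rhotilde}
Suppose that $U$ is not a pair of pants. There is an equivariant $\Kos_{\partial U}$--linear chain map $\tilde\rho:P(U)\to P(U)$ that is the identity over reducible cells, such that the following hold for each framed $k$--simplex $\tilde s$, where $r=|A(s)|$.
\begin{enumerate}[label=(\alph*)]
\item $\tilde\rho(\tilde s)$ lies over cells with $|A(e)|\lesssim r$. Those that are not reducible belong to a finite set of orbits that depends only on $k$.
\item For $q\ge1$, the part of $\tilde\rho(\tilde s)$ of twist degree $q$ has norm $\lesssim r^q$.
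\item If $k\ge2$, then the part of twist degree zero has norm $\lesssim1$. If $k=1$, then it has norm $\lesssim r$, even when the part over each cell $e$ is weighted by $|A(e)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a chain map of $K(U)$ that fixes reducible cells and sends each filling simplex $s$ to $\lambda\rho(s)$. Lift it by induction on dimension: apply Lemma~\ref{lift} with $z=\tilde\rho(\partial\tilde s)$, $b=\lambda\rho(s)$ and $A=A(\tilde s)$, and average. We maintain that $\tilde\rho(\tilde s)$ is uniformly near $A$, and that
\begin{equation}\label{dominate}
m_A(\tilde\rho(\tilde s);e)\lesssim\sum_{s':A(s')\subset A(s)}\ \sum_{u:A(u)\supset A(e)}|\rho(s')_u|.
\end{equation}
The outer sum has boundedly many terms, of bounded dimension. By Lemma~\ref{lift}, it is enough to check these two properties for $z$. The terms of $\partial\tilde s$ over a reducible cell $e$ are accounted for by a reducible simplex $s'$ with $A(s')=A(e)$. The other terms are bounded multiples of elements $\eta_I\tilde s'$, with $I\subset\partial U$, $A(s')\subset A(s)$, and $\pi_\beta(\tilde s')$ uniformly close to $\pi_\beta(\tilde s)$ for $\beta\in\partial U$. The inductive hypothesis applies to these, because enlarging a reference preserves nearness and does not increase mass.

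Part (a) follows from \eqref{dominate} and Theorem~\ref{straighten}(i), since a cell with $A(e)\subset A(u)$ is reducible if $u$ is. If $A(e)\subset A(u)$ and $I\subset\sigma(e)\cup\partial U$ has $q\ge1$ elements, then $\prod_{\beta\in I}w_\beta\lesssim w_A(u)r^{q-1}$. So \eqref{dominate} and Theorem~\ref{straighten}(iii) give (b), and also (c) for $k=1$. For $k\ge2$, part (c) follows from Theorem~\ref{straighten}(ii) and the last sentence of Lemma~\ref{lift}.
\end{proof}

\begin{proposition}\label{f}
There are natural, $\Kos_{\partial U}$--linear, augmentation-preserving chain maps $f:P(U)\to P(U)$, which on each $P(U,\sigma)$ are the tensor products of the maps for the pieces, with the following property.
\begin{enumerate}
\item[$(*)$] For each $k$, the images $\bar f(\eta_I\tilde e)\in Q(U)$ of the basis elements of degree $k$ lie in a finite-dimensional subspace. The part of $\bar f(\eta_I\tilde e)$ of twist degree $q$ vanishes if $q<\#I$, and has norm $\lesssim|A(e)|^{q-\#I}$ otherwise.
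\end{enumerate}
\end{proposition}

\begin{proof}
For a pair of pants, take the identity. By induction on complexity, tensor products define $f$ over reducible cells. Property $(*)$ holds there, because there are finitely many orbits of multicurves, and the gluing maps $\bigotimes Q(V)\to Q(U)$ add twist degrees. It remains to define $f$ on framed simplices. By linearity, we need only check $(*)$ when $I=\varnothing$.

Use acyclicity to extend $f$ to some equivariant $\Kos_{\partial U}$--linear chain map $f_0$ of $P(U)$, and put $f_1=f_0\tilde\rho$. The map $f_0$ satisfies $(*)$ over reducible cells, and over any finite set of orbits. By Lemma~\ref{rhotilde}, $\bar f_1$ therefore has finite-dimensional image in each degree, and satisfies $(*)$ on framed simplices of dimension at least two. On framed edges, that lemma gives $\|\bar f_1(\tilde s)\|\lesssim|A(s)|$. We have to correct the part of twist degree zero.

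The finite group $\Mod(U)/\PMod(U)$ acts on $Q(U)$, and all choices in this paragraph are made equivariantly. Choose a finite-dimensional subspace $Z^0\oplus Z^1\subset Q_1(U)$, graded by twist degree, that contains the image of $\bar f_1$ in degree one. Note that $\partial Z^1=0$. Write $Z^0=Z'\oplus Z''$, where $Z'$ is the kernel of $\partial$. By Lemma~\ref{H1}, there is a linear map $\gamma:Z'\to Q_2(U)$ such that $x-\partial\gamma(x)$ always has twist degree one. Extend $\gamma$ by zero on $Z''\oplus Z^1$. For any $x\in Z^0\oplus Z^1$, the part of $x-\partial\gamma(x)$ of twist degree zero is the $Z''$--component of $x$, so it has norm $\lesssim\|\partial x\|$.

Let $h:P(U)\to P(U)$ be an equivariant $\Kos_{\partial U}$--linear map of degree one that sends each framed edge $\tilde s$ to a lift of $\gamma(\bar f_1\tilde s)$. Take it to vanish over reducible cells and over filling simplices of other dimensions. Put $f=f_1-\partial h-h\partial$. This agrees with the earlier definition over reducible cells. Let $\tilde s$ be a framed $k$--simplex, and put $r=|A(s)|$.

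If $k=1$, then $\bar f(\tilde s)=x-\partial\gamma(x)$, where $x=\bar f_1(\tilde s)$. We have $\|x\|\lesssim r$ and $\|\partial x\|\lesssim1$, so $(*)$ holds.

If $k=2$, then $\bar h(\partial\tilde s)=\gamma(\bar f_1y)$, where $y$ is the part of $\partial\tilde s$ over filling edges. Now $\bar f_1y=\partial\bar f_1(\tilde s)-\bar f_1(\partial\tilde s-y)$. Both terms on the right have bounded part of twist degree zero, the second because $\partial\tilde s-y$ lies over reducible cells. Since $\gamma$ vanishes on $Z^1$, the correction $\bar h(\partial\tilde s)$ is bounded.

If $k\ge3$, then the part of $\partial\tilde s$ over filling edges is a combination of elements $\eta_I\tilde s'$ with $I\subset\partial U$ and $\#I=k-2$. It has bounded norm by Proposition~\ref{P}(c). So $\bar h(\partial\tilde s)$ has positive twist degree and norm $\lesssim r$, which $(*)$ allows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
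Let $a\in H^k(G;\R)$ have weight $k+j$. It is nonzero on $F_{k-j}H_k(G)$, by Proposition~\ref{weight} if $j\ge1$, and trivially if $j=0$. Proposition~\ref{lower} gives the lower bound.

By Proposition~\ref{weight} again, $a$ vanishes on $F_{k-j-1}H_k(G)$. It is therefore represented by a cocycle $\omega:Q_k(S)\to\R$ that vanishes in twist degrees greater than $j$.

Let $A_0$ be the set of base and transversal curves of a marking with base $p$. For a tuple $\mathbf g=(g_0,\dots,g_l)$ of diameter at most $r\ge1$, put $A(\mathbf g)=\bigcup g_iA_0$. By \ref{df}, $|A(\mathbf g)|\lesssim r$. Using Lemma~\ref{lift} inductively, lift $\mathbf g\mapsto\lambda(g_0p\wedge\dots\wedge g_lp)$ to an equivariant chain map $\theta:C(G)\to P(S)$. The chain $\theta(\mathbf g)$ lies over $K(S)[A(\mathbf g)]$, is uniformly near $A(\mathbf g)$, and has bounded $A(\mathbf g)$--mass. Hence its part of twist degree $q$ has norm $\lesssim r^q$. By Proposition~\ref{f}, the same is true of $\bar f\theta(\mathbf g)$, and these chains lie in a fixed finite-dimensional space.

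It follows that the cocycle $c=\omega\bar f\theta$ has $|c|(r)=O(r^j)$. It represents $a$, because $f\theta$ is an equivariant augmentation-preserving map between projective resolutions.
\end{proof}

\section{Applications}

By Theorem~\ref{main}, restrictions on weights are restrictions on growth.

\begin{corollary}\label{gaps}
If a class in $H^k(\PMod(S_{g,n});\R)$ has growth degree $j$, then
\[
j\le\min\{k,\,6g-6+2n-k\}\qquad\text{and}\qquad k-j\notin\{1,3,5,7,9\}.
\]
In particular, for $k\ge2$, every $k$--cocycle of growth $o(r^k)$ is cohomologous to one of growth $O(r^{k-2})$.
\end{corollary}

\begin{proof}
By Section~\ref{sec:moduli}, some product of spaces $\Mbar_{g_i,n_i}$, of complex dimension $3g-3+n-j$, has nonzero cohomology in degree $k-j$. This gives the inequality. These spaces have no odd cohomology below degree $11$ \cite{ac,bfp}, and so neither do their products.
\end{proof}

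The second bound in the minimum is attained for closed surfaces of every large genus.

\begin{corollary}\label{top}
If $g=3$, $g=5$ or $g\ge7$, then $H^{4g-6}(\Mod(S_g);\R)$ contains a class of growth degree $2g$. The classes that have a representative of growth $o(r^{2g})$ form a subspace whose codimension grows at least exponentially with $g$.
\end{corollary}

\begin{proof}
By Theorem~\ref{main}, this subspace is $W_{6g-7}$. The quotient is the top-weight part of $H^{4g-6}(\M_g)$, which is nonzero for these $g$ and has at least exponentially growing dimension \cite{cgp}.
\end{proof}

Algebraic maps preserve weight filtrations. Between moduli spaces of curves, algebraicity is not needed for this.

\begin{corollary}
For every homomorphism $\phi:\PMod(S_{g,n})\to\PMod(S_{g',n'})$ between the groups of Theorem~\ref{main}, the map $\phi^*$ sends $W_wH^k(\M_{g',n'})$ into $W_wH^k(\M_{g,n})$, for all $w$ and $k$.
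\end{corollary}

\begin{proof}
Homomorphisms are Lipschitz for word metrics, so pulling back a cocycle preserves the bound $O(r^j)$.
\end{proof}

\begin{thebibliography}{CGP21}

\bibitem[AC98]{ac} E.~Arbarello and M.~Cornalba, \emph{Calculating cohomology groups of moduli spaces of curves via algebraic geometry}, Publ. Math. IH\'ES 88 (1998).

\bibitem[Beh06]{behrstock} J.~Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem[BFP24]{bfp} J.~Bergstr\"om, C.~Faber and S.~Payne, \emph{Polynomial point counts and odd cohomology vanishing on moduli spaces of stable curves}, Ann. of Math. 199 (2024).

\bibitem[BHS21]{bhs} J.~Behrstock, M.~Hagen and A.~Sisto, \emph{Quasiflats in hierarchically hyperbolic spaces}, Duke Math. J. 170 (2021).

\bibitem[BM08]{bm08} J.~Behrstock and Y.~Minsky, \emph{Dimension and rank for mapping class groups}, Ann. of Math. 167 (2008).

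\bibitem[BM11]{bm11} J.~Behrstock and Y.~Minsky, \emph{Centroids and the rapid decay property in mapping class groups}, J. Lond. Math. Soc. 84 (2011).

\bibitem[Bow08]{bowditchtight} B.~Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. 171 (2008).

\bibitem[Bow13]{bowditchcm} B.~Bowditch, \emph{Coarse median spaces and groups}, Pacific J. Math. 261 (2013).

\bibitem[CGP21]{cgp} M.~Chan, S.~Galatius and S.~Payne, \emph{Tropical curves, graph complexes, and top weight cohomology of $\M_g$}, J. Amer. Math. Soc. 34 (2021).

\bibitem[CL84]{cl} R.~Charney and R.~Lee, \emph{Moduli space of stable curves from a homotopy viewpoint}, J. Differential Geom. 20 (1984).

\bibitem[CM90]{cm} A.~Connes and H.~Moscovici, \emph{Cyclic cohomology, the Novikov conjecture and hyperbolic groups}, Topology 29 (1990).

\bibitem[Del71]{deligne} P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES 40 (1971).

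\bibitem[GK98]{gk} E.~Getzler and M.~Kapranov, \emph{Modular operads}, Compositio Math. 110 (1998).

\bibitem[Gro82]{gromov} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem[Ham20]{hamenstadt} U.~Hamenst\"adt, \emph{Signature of surface bundles and bounded cohomology}, arXiv:2011.05792.

\bibitem[HK14]{hk} J.~Hubbard and S.~Koch, \emph{An analytic construction of the Deligne--Mumford compactification of the moduli space of curves}, J. Differential Geom. 98 (2014).

\bibitem[KSV95]{ksv} T.~Kimura, J.~Stasheff and A.~Voronov, \emph{On operad structures of moduli spaces and string theory}, Comm. Math. Phys. 171 (1995).

\bibitem[Mey06]{meyer} R.~Meyer, \emph{Combable groups have group cohomology of polynomial growth}, Q. J. Math. 57 (2006).

\bibitem[Min01]{mineyev} I.~Mineyev, \emph{Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001).

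\bibitem[MM99]{mm1} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999).

\bibitem[MM00]{mm2} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem[Mor88]{morita88} S.~Morita, \emph{Characteristic classes of surface bundles and bounded cohomology}, in A f\^ete of topology, Academic Press, 1988.

\bibitem[Mor99]{morita99} S.~Morita, \emph{Structure of the mapping class groups of surfaces: a survey and a prospect}, Geom. Topol. Monogr. 2 (1999).

\bibitem[Mos95]{mosher} L.~Mosher, \emph{Mapping class groups are automatic}, Ann. of Math. 142 (1995).

\bibitem[MY02]{my} I.~Mineyev and G.~Yu, \emph{The Baum--Connes conjecture for hyperbolic groups}, Invent. Math. 149 (2002).

\bibitem[Rol98]{roller} M.~Roller, \emph{Poc sets, median algebras and group actions}, Habilitationsschrift, Regensburg, 1998.

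\bibitem[Ste77]{steenbrink} J.~Steenbrink, \emph{Mixed Hodge structure on the vanishing cohomology}, in Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.

\bibitem[V\"ai05]{vaisala} J.~V\"ais\"al\"a, \emph{Gromov hyperbolic spaces}, Expo. Math. 23 (2005).

\bibitem[Wal61]{wall} C.~T.~C.~Wall, \emph{Resolutions for extensions of groups}, Proc. Cambridge Philos. Soc. 57 (1961).

\bibitem[Wat13]{watanabe} Y.~Watanabe, \emph{Uniform local finiteness of the curve graph via subsurface projections}, arXiv:1312.5040.

\bibitem[Wol03]{wolpert} S.~Wolpert, \emph{Geometry of the Weil--Petersson completion of Teichm\"uller space}, Surveys in Differential Geometry VIII, International Press, 2003.

\end{thebibliography}
\end{document}
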